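# ANALYSIS OF RANDOM ROW OPERATIONS

Claude

*Autonomous unpublished manuscript*

An invertible $n\times n$ binary matrix is scrambled by repeatedly adding a random row to another random row. We show that the total variation mixing time of this walk, and of its lazy version, is of order $n^2/\log n$. The previous upper bound was $O(n^2\log n)$. The $L^2$ mixing time is at least of order $n^2$, so the result cannot be reached by bounding $L^2$ distances. The proof uses a comparison inequality for entropy.

**1. Introduction.** A random invertible matrix over $\mathbb F_2$ can be generated by starting from the identity and, at each step, adding one row to another. This is the transvection walk. It is also the product replacement chain on bases of $\mathbb F_2^n$, and it describes a random circuit of controlled-not gates.

Diaconis and Saloff-Coste [6] proved that $O(n^4)$ steps suffice. Kassabov's spectral gap estimate [10] gives $O(n^3)$, and Ben-Hamou's log-Sobolev inequality [2] gives $O(n^2\log n)$, the best bound that we know of. For a single column see [4], and for the walk over $\mathbb Z_p$ see [3]. In the other direction, counting shows that order $n^2/\log n$ steps are needed. This is also the order of the diameter [1, 12], but the known short words for a matrix are highly structured. Here we show that random words do as well, up to a constant.

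To fix notation, let $G=GL_n(\mathbb F_2)$ and let $\pi$ be uniform on $G$. For $j\ne i$ put $E_{ji}=I+e_je_i^T$, so that left multiplication by $E_{ji}$ adds row $i$ to row $j$. Let $p_n$ be uniform on these $n(n-1)$ matrices, and let $q_n=\frac12(p_n+\delta_I)$. Write $T$ for the total variation mixing time.

THEOREM 1.1. *There is a constant $C$ such that, for all large $n$ and for both $q=p_n$ and $q=q_n$,*
$$\frac{n^2-3}{2\log_2 n}\le T(G,q)\le \frac{Cn^2}{\log n}.$$

This determines the order of the mixing time. We do not identify the constant or decide whether there is a cut-off.

The upper bound follows from an estimate that holds for every initial distribution. Let $X$ be a random element of $G$, and let $(X_t)$ be the walk driven by $q_n$ from $X_0=X$. Write $H$ for entropy, and define the *deficiency* and the entropy increments by
$$D(X)=n^2\log2-H(X),\qquad h_t=H(X_{t+1})-H(X_t).$$
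Let $\omega$ be the least odd integer with $\omega\ge n^{1/20}$, and set
$$\tau=\lceil4n\log\omega\rceil,\qquad \kappa(X)=h_0+h_\tau+\frac1\tau\sum_{t<\tau}h_t.$$

THEOREM 1.2. *There are constants $C_0\geq1$ and $n_0$ such that the following holds for $n\ge n_0$. If $\kappa=\kappa(X)\le(\log n)/(4C_0)$, there is a set $\mathcal G\subset G$ such that:*

(1) $P(X\notin\mathcal G)\le C_0(\kappa/\log n+n^{-10})$;

(2) *if $\tilde X$ has the law of $X$ conditioned on $\mathcal G$, then* $D(\tilde X)\le\kappa n^{1.96}+n^{0.2}$.

Thus the walk gains entropy at a rate of order $\log n$ per step, the largest possible, until most of its mass has small deficiency.

Our argument resembles the comparison method of [5], in the form used by Goel [7] for top to bottom-$k$ shuffles. There, a move of an auxiliary walk is written as a short word conjugated by a long one, and the lengths of the words set the price of the comparison. Comparison of Dirichlet forms controls $L^2$ mixing, which is too slow here (Remark 5.1). Our comparison differs in two ways. We compare entropy increments, and we let one conjugating word serve a large batch of commuting moves, so that its cost becomes negligible. Sharing work among many rows is also the source of the saving in [1, 12].

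After conjugation, each move adds a sum of many rows to many other rows. If the matrix is far from uniform, such a move can be identified from its effect, and this forces the entropy to grow. The row-by-row decomposition at the end of the argument is related to the one in [2].

Section 2 collects notation and known results. Section 3 proves the comparison inequality. Theorems 1.2 and 1.1 are proved in Sections 4 and 5.

**2. Notation and basics.** For a measure $q$ on $G$, let $T(G,q)$ be the least $t$ with $\|q^t-\pi\|_{\rm TV}\le1/4$. Logarithms are natural unless marked. We write $a\preceq b$ if $a\le Cb$ for a universal constant $C$, and we assume throughout that $n$ is large. Row $j$ of $X$ is $X^j$, and $X^A$ is the family of rows indexed by $A$. The weight $|v|$ of a binary vector is its number of ones. Note that $|G|\ge2^{n^2}/4$.

We write $I(\,\cdot\,;\cdot\,)$ for mutual information. If $s$ and $X$ are independent elements of $G$, then
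$$H(sX)-H(X)=I(s;sX)\ge0.$$
In particular, $h_t\ge0$. The next inequality is of a standard type (cf. [9]).

LEMMA 2.1. *If $s_1,\dots,s_l,X$ are independent and the $s_i$ take values in a common abelian subgroup, then*
$$H(s_1\cdots s_lX)-H(X)\le\sum_i\,[H(s_iX)-H(X)].$$

PROOF. The $i$th increment is $I(s_i;s_1\cdots s_{i-1}s_iX)$. By data processing, this is at most $I(s_i;s_iX)$. $\square$

Relative entropy dominates squared Hellinger distance. Hence, if $\varepsilon$ is a fair bit and $Y$ has law $\mu_\varepsilon$ given $\varepsilon$, then
$$I(\varepsilon;Y)\ge\tfrac14\sum_y\big(\sqrt{\mu_0(y)}-\sqrt{\mu_1(y)}\big)^2.\tag{2.1}$$
For $X$ with law $\mu$, define
$$\mathcal E(X)=\frac1{n(n-1)}\sum_{j\ne i}\sum_{y\in G}\big(\sqrt{\mu(y)}-\sqrt{\mu(E_{ji}y)}\big)^2.$$
By (2.1) and concavity of entropy, $\mathcal E(X)\le4h_0\le4\kappa(X)$.

THEOREM 2.1 ([10]). *The spectral gap of $p_n$ is at least $c/n$, for a universal $c>0$.*

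THEOREM 2.2 ([2]). *For every $n\ge2$ and every random element $X$ of $GL_n(\mathbb F_2)$,*
$$\log|GL_n(\mathbb F_2)|-H(X)\preceq n^2\mathcal E(X).$$

On a cube $\mathbb F_2^J$, let $\langle\cdot\rangle$ denote the uniform average, with norm $\|\cdot\|$ and Fourier coefficients $\hat h(\eta)$. Put $\operatorname{Ent}(f)=\langle f\log f\rangle-\langle f\rangle\log\langle f\rangle$. Gross's inequality [8] states that
$$\operatorname{Ent}(h^2)\le2\sum_\eta|\eta|\,\hat h(\eta)^2=\tfrac12\sum_{i\in J}\|h-h(\cdot+e_i)\|^2.\tag{2.2}$$
We also use the variational inequality
$$\langle h^2\psi\rangle\le\operatorname{Ent}(h^2)+\|h\|^2\log\langle e^\psi\rangle.\tag{2.3}$$

**3. A comparison inequality for entropy.** In this section and the next, $X$ is fixed and $\kappa=\kappa(X)$. Let $g$ be a product of $\tau$ independent steps with law $q_n$, independent of $X$.

LEMMA 3.1. *Let $W$ be the weight of a given row or column of $g$ or $g^{-1}$. Then $EW^2\preceq\omega^4$ and $P(W<\omega)\preceq1/\omega$.*

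PROOF. The measure $q_n$ is invariant under inversion, transposition and relabeling. So it is enough to follow the weight $W_t$ of one column of the walk started at $I$. From weight $w$, it changes by $\pm1$ with probability $w/(2n)$, and it decreases with probability $w(w-1)/(2n(n-1))$. Thus $E[W_t(W_t+1)]$ grows by a factor of at most $1+1/n$ per step. This gives $EW_t^2\preceq\omega^4$ for $t\le\tau$.

It follows that the probability of a decrease before time $\tau$ is $\preceq\tau\omega^4/n^2\preceq1/\omega$. Until the first decrease, $W_t$ agrees with the chain that increases with probability $w/(2n)$ and otherwise holds. The time that chain takes to reach $\omega$ has the law of the time needed to collect $\omega-1$ coupons, each drawn with probability $1/(2n)$. It exceeds $\tau$ with probability at most $\omega e^{-\tau/(2n)}\le1/\omega$. $\square$

We now describe the auxiliary move, and the part of its result that an observer is allowed to see. Put $L=\lfloor\sqrt\omega\rfloor$.

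DEFINITION 3.1. Let $s$ be an integer with $n/\omega^3\le s\le n/\omega^2$. A *pattern of size $s$* consists of:

- disjoint sets $U,U'\subset\{1,\dots,n\}$, each of size $s$;
- a set $S\subset U$ of size $\omega$;
- disjoint sets $V_1,\dots,V_L$, each of size $\omega$, contained in $J=(U\cup U')^c$.

Take a uniform pattern $\mathcal P$, a fair bit $\varepsilon$ and a uniform $\iota\in\{1,\dots,L\}$, independent of each other and of $X$. Let $\Lambda$ be the span of the rows $X^{U'}$. The *observation* is
$$O=\Big(X^{U^c},\ \Big(X^j+\varepsilon\sum_{i\in V_\iota}X^i\ \bmod\Lambda\Big)_{j\in S}\Big).$$

LEMMA 3.2. *For every size $s$ in Definition 3.1, $I(\varepsilon,\iota;O\mid\mathcal P)\le2\kappa$.*

PROOF. Put $a=\lfloor n/\omega^6\rfloor$ and $r=\lfloor a/L\rfloor$. Then $ar\ge\tau$. Choose uniformly at random an ordered set $A$ of $a$ indices and ordered sets $B_1,\dots,B_r$ of $L$ indices each, all disjoint. Call this choice $\ell$.

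A *cell* is a pair $(j,b)$ with $j\in A$ and $b\le r$. Give each cell an independent *choice*, consisting of a fair bit $\varepsilon_{jb}$ and a uniform index $i_{jb}\in B_b$. The corresponding moves commute, and their product is
$$\sigma=\prod_{j,b}E_{j,i_{jb}}^{\varepsilon_{jb}}=I+\sum_{j,b}\varepsilon_{jb}\,e_je_{i_{jb}}^T.$$
Averaged over $\ell$, each factor has law $q_n$. So Lemma 2.1 and concavity give $H(\sigma gX\mid\ell)-H(gX)\le ar\,h_\tau$. Since conditioning reduces entropy,
$$\begin{aligned}I(\text{choices};\,g^{-1}\sigma gX\mid g,\ell)&=H(\sigma gX\mid g,\ell)-H(X)\\&\le ar\,h_\tau+\sum_{t<\tau}h_t\le ar\kappa.\end{aligned}\tag{3.1}$$

Put $w_j=g^{-1}e_j$ for $j\in A$, and $v_i=g^Te_i$ for $i\in\bigcup_bB_b$. Then
$$g^{-1}\sigma g=I+\sum_{j,b}\varepsilon_{jb}\,w_jv_{i_{jb}}^T.$$
Call one of these vectors *good* if its weight is at least $\omega$ and its support meets the support of no other vector in the family. Call the cell $(j,b)$ good if $w_j$ and all $v_i$ with $i\in B_b$ are good, and the total weight of the family is at most $n/\omega^3$.

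Given $g$, two specified members of the family have intersecting supports with probability at most
$$\frac1{n(n-1)}\sum_zc(z)c'(z),$$
where each of $c(z)$ and $c'(z)$ is the weight of row $z$ of $g^{-1}$ or of column $z$ of $g$. By Lemma 3.1 and Cauchy–Schwarz, the mean of this bound is $\preceq\omega^4/n$. There are at most $2a$ vectors, so each one fails to be good with probability $\preceq1/\omega$. The total weight has mean $\preceq a\omega^2\le n/\omega^4$. Hence each cell is good with probability at least $1-O(L/\omega)\ge1/2$.

Condition on $(g,\ell)$, and define
$$X^*=X+\sum_{(j,b)\text{ good}}\varepsilon_{jb}\,w_j\,v_{i_{jb}}^TX.$$
If the choices in the other cells are revealed, their moves can be undone, because all the moves commute. The choices are independent, so
$$I(\text{choices};\,g^{-1}\sigma gX)\ge I(\text{good choices};X^*)\ge\sum_{(j,b)\text{ good}}I(\varepsilon_{jb},i_{jb};X^*).\tag{3.2}$$

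Fix a good cell $(j,b)$. We build a pattern from it, making each selection uniformly.

1. Take $S$ inside the support of $w_j$.
2. Take $V_1,\dots,V_L$ inside the respective supports of the $v_i$ with $i\in B_b$.
3. Take $U$ to contain the supports of all good $w$'s and to avoid those of all good $v$'s.
4. Take $U'$ disjoint from $U$ and from the $V_l$, containing all remaining points in the supports of good $v$'s.

The law of the family of vectors is invariant under permutations of the coordinates, and so is the event that the cell is good. Therefore, conditional on that event alone, the pattern is uniform. It is also independent of $X$ and of the choices.

The rows of $X^*$ outside $U$ are those of $X$. Modulo $\Lambda$, a row in $S$ has been changed only by the cell $(j,b)$, in the manner of Definition 3.1. So $X^*$ and the pattern determine $O$. The mean of the right-hand side of (3.2) is thus at least $(ar/2)\,I(\varepsilon,\iota;O\mid\mathcal P)$. Now apply (3.1). $\square$

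**4. Proof of Theorem 1.2.** We apply Lemma 3.2 with two sizes, $u$ and $m$. Set
$$u=\lceil n/\omega^3\rceil,\qquad M=\lceil15\log n\rceil,\qquad m=Mu,$$
$$x=\frac{10n\log^2n}{\omega},\qquad p=\frac{\kappa}{\log n}+n^{-10}.$$
The parameter $x$ separates small from large values of the conditional log-density of a row.

4.1. *Small conditional densities.* Here patterns have size $m$, and $N=|J|=n-2m$. Choose a complement to the span of $X^{U^c}$, with a basis, by a rule depending only on $U$ and $X^{U^c}$. Each row $j\in U$ can then be written uniquely as
$$X^j=\bar X^j+\sum_{i\notin U}Z^j_iX^i,\tag{4.1}$$
with $\bar X^j$ in the complement.

Let $j$ be uniform in $U$, and put
$$Z=(Z^j_i)_{i\in J},\qquad \mathcal C=(U,U',j,X^{U^c},\bar X^j).$$
Let $f$ be the density, relative to the uniform law on $\mathbb F_2^J$, of $Z$ given $\mathcal C$. For values of $\mathcal C$ of probability zero, take $f=1$. Finally, let $\phi(t)=t\log t-t+1$.

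LEMMA 4.1. $\;E\big\langle\phi(f)\mathbf 1_{\{f\le e^{2x}\}}\big\rangle\preceq x\kappa.$

PROOF. Put $h=\sqrt f$. Let $V$ be a uniform vector of weight $\omega$ in $\mathbb F_2^J$, and let $\gamma$ be the average of $\|h-h(\cdot+V)\|^2$ over $V$. We may take $j$ uniform in $S$. The observation then determines $\mathcal C$ and $Z+\varepsilon\mathbf 1_{V_\iota}$. So (2.1) and Lemma 3.2 give
$$E\gamma\le4I(\varepsilon;O\mid\iota,\mathcal P)\le8\kappa.$$

Fix $\eta\in\mathbb F_2^J$ and put $\alpha=\min(1,\omega|\eta|/N)$. Draw $\omega$ independent uniform points of $J$. An odd number of them fall in the support of $\eta$ with probability
$$\tfrac12\big(1-(1-2|\eta|/N)^\omega\big)\ge c\alpha,$$
where we use that $\omega$ is odd. The probability that two points coincide and some point falls in that support is at most $\omega^2\alpha/N$. Thus $P(\eta\cdot V=1)\ge c\alpha/2$, and
$$\sum_\eta\min(1,\omega|\eta|/N)\,\hat h(\eta)^2\preceq\gamma.\tag{4.2}$$

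Write $h-1=h'+h''$, where $h'$ contains the frequencies with $|\eta|\le N/\omega$. Since $(1-\langle h\rangle)^2\le\sum_{\eta\ne0}\hat h(\eta)^2$, inequalities (4.2) and (2.2) give
$$\|h'\|^2+\operatorname{Ent}(h'^2)\preceq(N/\omega)\gamma,\qquad\|h''\|^2\preceq\gamma.$$
Let $\psi=\min(\log^+f,2x)$, so that $\langle e^\psi\rangle\le2$. We have $\phi(t)\preceq(\sqrt t-1)^2(1+\log^+t)$ for $t\ge0$. Applying (2.3) to $h'$,
$$\big\langle\phi(f)\mathbf 1_{\{f\le e^{2x}\}}\big\rangle\preceq\big\langle(h'^2+h''^2)(1+\psi)\big\rangle\preceq(N/\omega+x)\gamma\preceq x\gamma.$$
Take expectations. $\square$

4.2. *Large conditional densities.* For $j\in U$, let $d(j,U)$ be the logarithm of $2^n$ times the conditional probability, given $X^{U^c}$, of the realized value of $X^j$. This is a function of $X$, $j$ and $U$. The next lemma supplies the factor $\log n$.

LEMMA 4.2. *For a uniform pattern of size $u$,*
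$$P\big(d(j,U)>x\text{ for some }j\in S\big)\preceq p.$$

PROOF. Condition on $U,U',S$ and $X^{U^c}$, and put $N=|J|=n-2u$. Let $\nu$ be the conditional law of
$$\Xi=(X^j\bmod\Lambda)_{j\in S}\in(\mathbb F_2^n/\Lambda)^S.$$
The group $\mathbb F_2^J$ acts freely on this space, with $z$ adding $\sum_iz_iX^i$ to every component. We write the action additively and identify sets with their indicator vectors.

For each $j\in S$, at most $2^ne^{-x}$ values of $X^j$ give $d(j,U)>x$. Let $F$ be the set of tuples in which some component is the image of such a value. Then $F$ occupies a fraction at most $\delta=\omega4^ue^{-x}$ of each orbit.

Let $Q$ be the operator that averages over translation by a sum of $2\omega$ independent uniform coordinate vectors. On each orbit, its eigenvalue at $\eta$ is $(1-2|\eta|/N)^{2\omega}$. Put $k=\lceil3(n/\omega)\log n\rceil$. The eigenvalue is at most $n^{-12}$ unless $\min(|\eta|,N-|\eta|)<k$, and there are at most $2n^k$ such frequencies. If $h$ is supported on $F$, each frequency carries at most a fraction $\delta$ of the squared norm of $h$ on any orbit. Our choice of $x$ gives $2n^k\delta\le n^{-24}$. Hence, in $\ell^2$,
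$$\|Qh\|_2\le2n^{-12}\|h\|_2.$$

For $l\ne l'$, the vector $V_l+V_{l'}$ is uniform of weight $2\omega$. Its law is at most twice the law that defines $Q$, since $\omega^2=o(N)$. By Markov's inequality,
$$\begin{aligned}P\big(\Xi\in F,\ \nu(\Xi+V_l+V_{l'})\ge\nu(\Xi)/L\big)&\le2\sqrt L\sum_y\mathbf 1_F(y)\sqrt{\nu(y)}\,(Q\sqrt\nu)(y)\\&\le4\sqrt L\,n^{-12}.\end{aligned}$$

Given $\varepsilon=1$, the observer sees $\Xi+V_\iota$. The posterior probability of $l$ is proportional to $\nu(\Xi+V_\iota+V_l)$. By a union bound over $l\ne\iota$, the true index has posterior probability at least $1/2$ with probability at least $P(\Xi\in F)-n^{-10}$. Such a posterior has entropy at most $\log2+\frac12\log L\le\frac34\log L$. Removing the conditioning and using Lemma 3.2,
$$2\kappa\ge I(\iota;O\mid\varepsilon,\mathcal P)\ge\tfrac18\big(P(\Xi\in F)-n^{-10}\big)\log L.$$
Since $\log n\preceq\log L$, the result follows. $\square$

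For a fixed value of $X$, call row $j$ *predictable* if $d(j,U)>x$ for more than half of the sets $U\ni j$ of size $u$. Let $\beta=\beta(X)$ be the fraction of rows that are predictable, and define
$$\mathcal G=\{\omega\beta<1\}.$$

LEMMA 4.3. *We have $P(X\notin\mathcal G)\preceq p$. Moreover, with $f$ and $Z$ as in Section 4.1,*
$$P\big(f(Z)>e^{2x},\ X\in\mathcal G\big)\preceq p/\omega+n^{-10}.$$

PROOF. Fix $X$ with $\beta>0$, and take a uniform pattern of size $u$. Consider the first
$$l=\min\big(\omega,\max(1,\lfloor1/(2\beta)\rfloor)\big)$$
elements of $S$ in a random order. Each of them, with probability at least $\beta/2$, is predictable and satisfies $d(j,U)>x$. Any two are both predictable with probability at most $\beta^2$. By Bonferroni's inequality, the event in Lemma 4.2 has conditional probability at least
$$\frac{l\beta}2-\frac{l(l-1)\beta^2}2\ge\frac{l\beta}4\ge\frac1{16}\min(1,\omega\beta).$$
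Thus $E\min(1,\omega\beta)\preceq p$. This proves the first claim, and also that $E[\beta\mathbf 1_{\mathcal G}]\preceq p/\omega$.

For the second claim, generate the sets of Section 4.1 as follows. Choose $j$ uniformly. Choose independent uniform sets $U_1,\dots,U_M$ of size $u$ containing $j$. Enlarge their union uniformly to a set $U$ of size $m$, and choose $U'$ uniformly outside $U$.

Given these sets and $X^{U^c}$, at most $2^ne^{-2x}$ values of $X^j$ give $f(Z)>e^{2x}$. This set of values is also determined by $X^{U_k^c}$, because $U_k\subset U$. Hence, for each $k$,
$$P\big(f(Z)>e^{2x},\ d(j,U_k)\le x\big)\le e^{-x}.$$
If $j$ is not predictable, then, given $X$ and $j$, all $M$ inequalities $d(j,U_k)>x$ hold with probability at most $2^{-M}\le n^{-10}$. So the probability in the lemma is at most $E[\beta\mathbf 1_{\mathcal G}]+n^{-10}+Me^{-x}$. $\square$

4.3. *From rows to the whole matrix.* For any random element $Y$ of $G$, form $Z$ and $\mathcal C$ from $Y$ as in Section 4.1, and put
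$$\Phi(Y)=(n-2m)\log2-H(Z\mid\mathcal C).$$

LEMMA 4.4. $\;D(Y)\preceq n\Phi(Y)+mn\,\mathcal E(Y)+n/m.$

PROOF. Write $\mathcal E=\mathcal E(Y)$. All entropies below are averaged over the random index sets. Let
$$\delta_l=n\log2-H(Y^j\mid Y^{U^c}),\qquad |U|=l,\ j\in U.$$
This is nonnegative and nonincreasing in $l$, and the chain rule gives $D(Y)=\sum_{l=1}^n\delta_l$. So, with $|U|=m$ from now on,
$$D(Y)\le\big[mn\log2-H(Y^U\mid Y^{U^c})\big]+n\delta_m.\tag{4.3}$$

Use the coordinates (4.1), in which $\bar Y^U$ is an invertible $m\times m$ matrix. A move $E_{ji}$ with $j,i\in U$ fixes $Y^{U^c}$ and acts on $\bar Y^U$ as a row operation. A move with $j\in U$ and $i\notin U$ flips the single bit $Z^j_i$. Hellinger distance does not increase on passing to a marginal. Therefore Theorem 2.2, applied in dimension $m$ conditionally on $Y^{U^c}$, gives
$$m^2\log2-H(\bar Y^U\mid Y^{U^c})\preceq1+m^2\mathcal E.\tag{4.4}$$
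In the same way, (2.2) bounds the conditional deficiency of the $m(n-m)$ bits $Z^j_i$, given $\bar Y^U$ and $Y^{U^c}$, by $O(mn\mathcal E)$. So the bracket in (4.3) is $\preceq1+mn\mathcal E$.

To bound $\delta_m$, reveal row $j$ in three parts: $\bar Y^j$, then $Z$, then $(Z^j_i)_{i\in U'}$. By (4.4) and subadditivity of entropy, the first part contributes $\preceq1/m+m\mathcal E$. The second contributes $\Phi(Y)$. By (2.2), the third contributes $\preceq m\mathcal E$. Substitute in (4.3). $\square$

PROOF OF THEOREM 1.2. Part (1) is the first claim of Lemma 4.3, which fixes $C_0$. The hypothesis on $\kappa$ then gives $P(X\in\mathcal G)\ge1/2$.

Let $\mu$ be the law of $X$. Writing $\sqrt\mu\,\mathbf 1_{\mathcal G}=\sqrt\mu-\sqrt\mu\,\mathbf 1_{\mathcal G^c}$, we obtain
$$\mathcal E(\tilde X)\preceq\mathcal E(X)+P(X\notin\mathcal G)\preceq\kappa+p.$$

Next let $\theta(z)=P(X\in\mathcal G\mid\mathcal C,Z=z)$, where $\mathcal C$, $Z$ and $f$ refer to $X$. Then
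$$\Phi(\tilde X)=\frac{E\operatorname{Ent}(f\theta)}{P(X\in\mathcal G)}\le2E\langle\phi(f\theta)\rangle.$$
We claim that
$$\phi(f\theta)\preceq\phi(f)+f(1-\theta).$$
If $f\theta\ge1$, this holds because $\phi$ increases on $[1,\infty)$. If $f\theta<1$, use $(1-t)^2/2\le\phi(t)\le(1-t)^2$ on $[0,1]$, together with
$$1-f\theta\le(1-f)^++\min(1,f(1-\theta)).$$

Apply the claim where $f\le e^{2x}$. The remaining set has uniform measure at most $e^{-2x}$, and there we use $\phi(f\theta)\le nf\theta+1$. By Lemmas 4.1 and 4.3,
$$\begin{aligned}\Phi(\tilde X)&\preceq x\kappa+P(X\notin\mathcal G)+nP\big(f(Z)>e^{2x},X\in\mathcal G\big)+e^{-2x}\\&\preceq x\kappa+n^{-9}.\end{aligned}$$
Lemma 4.4 now gives
$$D(\tilde X)\preceq\kappa\,\frac{n^2\log^2n}{\omega}+\omega^3.$$
Since $\omega\sim n^{1/20}$, part (2) follows for large $n$. $\square$

**5. Proof of Theorem 1.1.** We treat the lazy walk first and then remove the laziness.

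LEMMA 5.1. $\;T(G,q_n)\preceq n^2/\log n.$

PROOF. For any initial law, $\sum_th_t\le D(X_0)$, and so $\sum_t\kappa(X_t)\le3D(X_0)$. Hence for every integer $R\ge1$ there is a deterministic $t<R$ with
$$\kappa(X_t)\le3D(X_0)/R.$$
A *round of length $R$* consists of running the walk to this time and then conditioning on the set $\mathcal G$ of Theorem 1.2. The conditioning changes the law by $P(X_t\notin\mathcal G)$ in total variation, and later steps do not increase this error.

Start at the identity, with a round of length $\lceil300C_0n^2/\log n\rceil$. Here $\kappa\le(\log n)/(100C_0)$. The error is at most $1/100+o(1)$, and the resulting deficiency is at most $n^{1.97}$.

Follow this with $100$ rounds of length $\lceil n^{1.98}\rceil$. A round that starts with deficiency $D\le n^{1.97}$ has $\kappa\le3n^{-0.01}$, so its error is $o(1)$. It ends with deficiency at most $3n^{-0.02}D+n^{0.2}$. After these rounds we have a law $\mu$ with deficiency at most $3n^{0.2}$.

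The relative entropy of $\mu$ with respect to $\pi$ is at most its deficiency. Thus
$$\sum_y\mu(y)\log^+\frac{\mu(y)}{\pi(y)}\le3n^{0.2}+1.$$
By Markov's inequality, conditioning on $\{\mu/\pi\le e^{\sqrt n}\}$ introduces an error of $o(1)$. It leaves a density bounded by $2e^{\sqrt n}$. By Theorem 2.1, a further $\lceil n^{1.6}\rceil$ lazy steps bring this law within $o(1)$ of $\pi$ in $L^2$.

We have used $O(n^2/\log n)$ steps, and the total error is at most $1/100+o(1)$. $\square$

To pass to $p_n$, we bound its least eigenvalue with a loop of odd length, as in [7, Section 4.1]. We also use a theorem of Peres and Sousi [13]: for any reversible chain $P$, the first time $t$ at which $\frac12(P^t+P^{t+1})$ is within $1/4$ of stationarity from every starting state is at most a universal constant times the mixing time of the lazy chain.

LEMMA 5.2. $\;T(G,p_n)\preceq T(G,q_n)+n.$

PROOF. For distinct $i,j,l$ we have $E_{ij}E_{jl}E_{ij}E_{jl}E_{il}=I$. Let $h$ be a unit eigenfunction of the walk with eigenvalue $\lambda$. Telescoping with alternating signs along this word gives
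$$2\le\sum_s\|h+h(s\,\cdot)\|_{L^2(\pi)},$$
where $s$ runs over its five letters. Square, apply Cauchy–Schwarz, and average over $i,j,l$. This yields $4\le50(1+\lambda)$. Together with Theorem 2.1, it shows that the absolute spectral gap of $p_n$ is at least $c'/n$.

By [13], there is a time $t\preceq T(G,q_n)$ at which $\frac12(p_n^t+p_n^{t+1})$ is within $1/4$ of $\pi$. Then $\min(p_n^t,2\pi)$ has mass at least $1/2$. After normalization this part has density at most $4$, so $O(n)$ further steps bring it within $1/20$ of $\pi$. At that time, the laws of the walk from any two starting points are within $0.55$ of each other. This maximal distance is submultiplicative (see [11]), and $0.55^3<1/4$. $\square$

PROOF OF THEOREM 1.1. Lemmas 5.1 and 5.2 give the upper bounds. After $t$ steps, either walk is supported on at most $n^{2t}$ matrices. If its distance from $\pi$ is at most $1/4$, then $n^{2t}\ge\frac34|G|\ge2^{n^2-3}$. This is the lower bound. $\square$

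REMARK 5.1. With probability $(1-1/(2n))^t$, the lazy walk does not use row $1$ as a source in its first $t$ steps. In that case its first column is still $e_1$, an event of stationary probability $1/(2^n-1)$. Hence
$$\|q_n^t/\pi\|_{L^2(\pi)}^2\ge(2^n-1)\Big(1-\frac1{2n}\Big)^{2t},$$
which tends to infinity for $t\le n^2/2$. The total variation mixing time is therefore of strictly smaller order than the $L^2$ mixing time.

## REFERENCES

[1] ANDRÉN, D., HELLSTRÖM, L. and MARKSTRÖM, K. (2007). On the complexity of matrix reduction over finite fields. *Adv. in Appl. Math.* **39** 428–452.

[2] BEN-HAMOU, A. (2025). Mixing time of a matrix random walk generated by elementary transvections. *Electron. Commun. Probab.* **30** 1–5.

[3] BEN-HAMOU, A. and OVERGAARD, S. (2026). Mixing time of the transvection walk on $\mathrm{SL}_n(\mathbb Z_p)$. arXiv:2610.25449.

[4] BEN-HAMOU, A. and PERES, Y. (2018). Cutoff for a stratified random walk on the hypercube. *Electron. Commun. Probab.* **23**.

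[5] DIACONIS, P. and SALOFF-COSTE, L. (1993). Comparison techniques for random walk on finite groups. *Ann. Probab.* **21** 2131–2156.

[6] DIACONIS, P. and SALOFF-COSTE, L. (1996). Walks on generating sets of abelian groups. *Probab. Theory Related Fields* **105** 393–421.

[7] GOEL, S. (2006). Analysis of top to bottom-$k$ shuffles. *Ann. Appl. Probab.* **16** 30–55.

[8] GROSS, L. (1975). Logarithmic Sobolev inequalities. *Amer. J. Math.* **97** 1061–1083.

[9] KAIMANOVICH, V. A. and VERSHIK, A. M. (1983). Random walks on discrete groups: Boundary and entropy. *Ann. Probab.* **11** 457–490.

[10] KASSABOV, M. (2005). Kazhdan constants for $\mathrm{SL}_n(\mathbb Z)$. *Internat. J. Algebra Comput.* **15** 971–995.

[11] LEVIN, D. A. and PERES, Y. (2017). *Markov Chains and Mixing Times*, 2nd ed. Amer. Math. Soc., Providence, RI.

[12] PATEL, K. N., MARKOV, I. L. and HAYES, J. P. (2008). Optimal synthesis of linear reversible circuits. *Quantum Inf. Comput.* **8** 282–294.

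[13] PERES, Y. and SOUSI, P. (2015). Mixing times are hitting times of large sets. *J. Theoret. Probab.* **28** 488–519.
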